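\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title{Pseudo-smoothable homeomorphisms of 4--manifolds\\ need not be smoothable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A homeomorphism of a closed smooth 4--manifold is constructed which is pseudo-isotopic to the identity but is not isotopic to any diffeomorphism. The obstruction is the sign of a flat connection in the orientation of instanton moduli spaces.
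\end{abstract}

\section{Introduction}

Two homeomorphisms of a closed manifold $M$ are \emph{pseudo-isotopic} if they are the restrictions to the two ends of a homeomorphism of $M\times[0,1]$. When $M$ is smooth, a homeomorphism is \emph{smoothable} if it is isotopic to a diffeomorphism, and \emph{pseudo-smoothable} if it is pseudo-isotopic to one. The two notions agree in dimensions up to three, where every homeomorphism is smoothable. They agree in dimensions five and above, because concordant smooth structures are isotopic \cite[Essay I]{KS}. They agree for simply connected 4--manifolds by the theorem of Perron and Quinn \cite{Pe,Qu,GGHKP}.

For general 4--manifolds the distinction is drawn by Galvin \cite{Ga}, and to our knowledge it has been open whether the notions differ. The non-smoothable homeomorphisms of Friedman--Morgan \cite{FM} and Donaldson \cite{D2} are detected by their action on homology, and those of \cite{Ga} by the Casson--Sullivan invariant. Both obstructions are invariant under pseudo-isotopy. Galvin and Nonino \cite{GN} give homeomorphisms which are pseudo-isotopic but not isotopic to the identity, which does not decide whether they are smoothable.

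We show that the notions differ. If $P$ is the Poincar\'e homology sphere, then $S^1\times P$ has a non-smoothable homeomorphism which is pseudo-isotopic to the identity, and so does each of its blow-ups. The homeomorphism comes from Farrell's device of wrapping an $h$--cobordism around a circle (see \cite{Ha}). It moves the fibre $P$ across a non-product $h$--cobordism of $P$, of the kind studied by Cappell--Shaneson \cite{CS} and Kwasik--Schultz \cite{KwS}. We obstruct smoothability with the sign that Donaldson's orientation \cite{D1} assigns to an irreducible flat connection. A known relation in Floer theory \cite{Fr,D3} forces this sign to be positive, and we show that it also records the sign of a determinant of Whitehead torsion.

Section~\ref{setup} collects the gauge theory we need. Section~\ref{sign} defines the sign and states the results, Theorems~\ref{torsion} and~\ref{main}. Sections~\ref{arc}--\ref{proof2} contain the proofs. Our references for background are \cite{D3}, \cite{FQ} and \cite{Mi}.

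\section{Gauge theory on cobordisms of the Poincar\'e sphere}\label{setup}

\textbf{Convention}\quad \textit{$\Gamma\subset SU(2)$ is the binary icosahedral group, of order $120$, and $P=S^3/\Gamma$ has the round metric. A \emph{cobordism} is a compact connected oriented smooth 4--manifold $X$, with $\partial X$ identified with $-P\sqcup P$, such that the two inclusions of $P$ induce isomorphisms on $\pi_1$ which agree up to conjugation.}

\medskip
All connections are $SU(2)$--connections. Let $\theta$ be the trivial connection on $P$, and $\alpha$ the flat connection given by the inclusion $\Gamma\subset SU(2)$. Each extends uniquely to a flat connection on a cobordism $X$, for which we use the same letter. For $a\in\{\theta,\alpha\}$ the groups $H^1(P;\ad a)$ and $H^2(P;\ad a)$ vanish, so $H^2(X;\ad a)$ has a non-degenerate intersection form. We write $\widehat X$ for $X$ with cylindrical ends attached.

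On a manifold with cylindrical ends, consider
\[
\delta_A=d_A^*\oplus d_A^+\colon \Omega^1(\ad)\to\Omega^0(\ad)\oplus\Omega^+(\ad)
\]
between weighted Sobolev spaces. Fix a small $\lambda>0$ and let $r$ be the distance along an end. The end is \emph{decaying} if we take the norm of $e^{\lambda r}\xi$ there, and \emph{growing} if we take the norm of $e^{-\lambda r}\xi$. On $\widehat X$ and on $\R\times P$, the incoming end is growing and the outgoing end is decaying. The \emph{charge} of $A$ is $\frac1{8\pi^2}\int\operatorname{Tr}(F_A\wedge F_A)$. It is positive for a non-flat instanton.

\begin{lemma}\label{instanton}
A connection on $\widehat X$ or $\R\times P$ with flat limits has charge in $\frac1{120}\Z$. Up to gauge equivalence and translation, $\R\times P$ carries exactly one instanton $I$ of charge $\frac1{120}$. For a suitable orientation of $P$ it runs from $\alpha$ to $\theta$. The operator $\delta_I$ is onto, and its kernel is spanned by the vector $v$ which translates $I$ in the positive direction.
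\end{lemma}

\begin{proof}
This is well known; compare \cite{Au}. A flat connection on $P$ becomes trivial on $S^3$, so $120$ times its Chern--Simons invariant is an integer. This gives the first claim.

An instanton of charge $\frac1{120}$ lifts to $\R\times S^3$ and extends to a $\Gamma$--invariant instanton of charge one on $S^4$. The charge one moduli space is the open 5--ball, with the linear action, and all its points are regular \cite{AHS}. The fixed set of $\Gamma$ is the axis through the poles, on which translations act simply transitively. The action on the bundle is unique, since $\Gamma$ is perfect. At the centre of the ball we have a half-spin bundle of $S^4$, on which $\Gamma$ acts by the defining representation at one pole and trivially at the other. Taking $\Gamma$--invariant parts of the deformation complex gives the statement about $\delta_I$.
\end{proof}

We give $P$ this orientation from now on.

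\begin{lemma}\label{flat}
Let $U$ be a connected oriented 4--manifold with finite fundamental group and cylindrical ends modelled on $P$ or $S^3$. Let $a$ be a flat connection which is trivial or equal to $\alpha$ on each end. Suppose that either
\begin{enumerate}
\item[(i)] $a$ is trivial and exactly one end is growing, or
\item[(ii)] $a$ is irreducible and every end on which it is trivial is decaying.
\end{enumerate}
Then $\delta_a$ is injective. Its cokernel is the space $H^+(U;\ad a)$ of $L^2$ harmonic self-dual forms, which is a maximal positive subspace of $H^2(U;\ad a)$.
\end{lemma}

\begin{proof}
Elements of the kernel and cokernel converge exponentially to translation invariant solutions on each end. These limits can be non-zero only where $a$ is trivial. For the kernel they have the form $c\,dr$ and occur on growing ends. For the cokernel they are constant sections of $\ad a$ and occur on decaying ends.

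Let $\delta_a\xi=0$. In case (i), integrating $d^*\xi=0$ shows that $c=0$ on the one growing end. So in both cases $\xi$ is an $L^2$ harmonic form. It vanishes, because $H^1(U;\ad a)=0$.

Let $d_as+d_a^*\omega=0$. Integration by parts gives $d_as=0$. Then $s=0$, because $s$ decays on the growing end in case (i) and by irreducibility in case (ii). Hence $\omega$ is an $L^2$ harmonic form. The cohomological description of $L^2$ harmonic forms is \cite[Proposition 4.9]{APS}.
\end{proof}

If $\eta$ is a linear map from $\R^m$ to the target of $\delta_A$ and $\delta_A\oplus\eta$ is onto, then
\[
\det\delta_A\cong\det\ker(\delta_A\oplus\eta)\otimes\det(\R^m)^* .
\]
We use the following standard form of linear gluing \cite[\S3.3]{D3}.

\begin{prop}\label{glue}
Join finitely many manifolds with connection along long necks, each time matching a decaying end to a growing end with the same flat limit. Suppose that on each piece $\delta_i\oplus\eta_i$ is onto, where $\eta_i$ takes values in compactly supported forms. If all the necks are long enough, then the glued operator augmented by all the $\eta_i$ is onto. Cutting off and projecting identifies its kernel with $\bigoplus_i\ker(\delta_i\oplus\eta_i)$. This holds uniformly and continuously in compact families.
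\end{prop}

\section{Orientation transport and statement of the results}\label{sign}

For a cobordism $X$, let $\B(X)$ be the space of gauge equivalence classes of connections on $\widehat X$ with incoming limit $\alpha$, outgoing limit $\theta$ and charge $\frac1{120}$. It is connected, since bundles with prescribed ends are classified by their charge. The line bundle $\det\delta$ over $\B(X)$ is orientable by Donaldson's theorem (\cite{D1}, \cite[\S5.4]{D3}).

For large $T$ there are two distinguished points of $\B(X)$. The point $A_\theta$ is obtained by gluing $I$ to the incoming end of $(\widehat X,\theta)$, at distance $T$. The point $A_\alpha$ is obtained by gluing $I$ to the outgoing end of $(\widehat X,\alpha)$, at distance $T$.

Let $O(X;a)$ be the two-element set of orientations of a maximal positive subspace of $H^2(X;\ad a)$. It does not depend on the subspace, since such subspaces form a contractible space. If the subspace is zero then $O(X;a)=\{\pm1\}$.

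Given $o\in O(X;a)$, choose a map $\eta$ from $\R^m$ to compactly supported self-dual forms whose projection to $H^+(\widehat X;\ad a)$ is an orientation preserving isomorphism. By Lemma~\ref{flat}, $\delta_a\oplus\eta$ is invertible. By Lemma~\ref{instanton} and Proposition~\ref{glue}, $\delta_{A_a}\oplus\eta$ is onto and its kernel is identified with $\R v$. This orients $\det\delta$ at $A_a$, and hence over all of $\B(X)$. (When $m=0$ we use the orientation given by $o\cdot v$.) Thus $O(X;\theta)$ and $O(X;\alpha)$ are both identified with the set of orientations of $\det\delta$, and we obtain a bijection
\[
t_X\colon O(X;\theta)\to O(X;\alpha).
\]
By continuity, $t_X$ is independent of $\eta$, of large $T$ and of the metric on $X$. It is therefore natural for diffeomorphisms which are the identity on the boundary.

The index of $\delta$ is constant on $\B(X)$. Computing it at both points shows that it equals $1-3b^+(X)$ and that $\dim H^+(\widehat X;\ad\alpha)=3b^+(X)$.

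\begin{defn}
If $b^+(X)=0$, then $t_X$ is multiplication by a sign, which we call $\epsilon(X)$.
\end{defn}

\begin{prop}\label{positive}
Every cobordism with $b^+(X)=0$ has $\epsilon(X)=1$.
\end{prop}

We next define a sign for Whitehead torsion. The representations $\ad\theta$ and $\ad\alpha$ take values in $SO(3)$. They turn a matrix $U\in GL_k(\Z\Gamma)$ into invertible real matrices of size $3k$. Put
\[
\chi(U)=\sign\det\bigl(\ad\theta(U)\bigr)\cdot\sign\det\bigl(\ad\alpha(U)\bigr).
\]
This equals $1$ on elementary matrices and on the units $\pm g$, $g\in\Gamma$. So it defines a homomorphism $\chi\colon\Wh(\Gamma)\to\{\pm1\}$. It is invariant under the standard involution, because both representations are orthogonal.

\begin{lemma}\label{unit}
There is a class $\tau\in\Wh(\Gamma)$ with $\chi(\tau)=-1$.
\end{lemma}

All 5--dimensional $h$--cobordisms below are relative to the boundary, that is, they come with a product structure over the boundary of the base.

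\begin{theorem}\label{torsion}
Let $X_0$ be a cobordism with $b^+(X_0)=0$. The torsion of every smooth $h$--cobordism on $X_0$ lies in the kernel of $\chi$.
\end{theorem}

\begin{theorem}\label{main}
Let $N$ be a closed smooth simply connected 4--manifold with definite intersection form, where $N=S^4$ is allowed, and let $M=(S^1\times P)\#N$. There is a homeomorphism $f$ of $M$ with the following properties.
\begin{enumerate}
\item[(i)] $f$ is pseudo-isotopic to the identity.
\item[(ii)] $f$ is not isotopic to any diffeomorphism. In fact the image of a fibre $\{\mathrm{pt}\}\times P$ under $f$ is not ambiently isotopic to any smooth submanifold.
\item[(iii)] Both properties persist for a lift of $f$ to any finite cyclic cover of $M$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (i), $f$ is homotopic to the identity and has zero Casson--Sullivan invariant. Our obstruction has order two and uses the torsion in $\pi_1(M)$. We do not know whether $f^2$ is smoothable, or whether there are examples with torsion-free fundamental group.
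\end{remark}

\section{The one-dimensional moduli space}\label{arc}

Here we prove Proposition~\ref{positive}. It is a special case of the relation between cobordism maps and the count of instantons limiting to $\theta$ (\cite[Theorem 7]{Fr}, \cite[\S7.2]{D3}). The argument is short in our setting, so we give it.

Let $\M\subset\B(X)$ be the space of instantons. These connections are not flat. None has holonomy in the normalizer of a circle, since this would force the same for $\alpha$. The generic metrics theorem (\cite{FU}, \cite[\S2]{KM}) therefore applies. After a change of metric in the interior of $X$, the space $\M$ is a regular 1--manifold, and $\det\delta$ restricts to its tangent bundle.

Consider a sequence in $\M$ with no convergent subsequence. There is no bubbling, since the charge is less than one. So a subsequence converges to a broken instanton with at least one non-flat piece on a cylinder \cite[\S5.1]{D3}. By Lemma~\ref{instanton}, that piece is $I$ and it carries all the charge. The piece on $\widehat X$ is then flat, and is determined by its limit on either end. This leaves two possibilities:
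\begin{itemize}
\item $I$ on the incoming end, followed by $\theta$ on $\widehat X$;
\item $\alpha$ on $\widehat X$, followed by $I$ on the outgoing end.
\end{itemize}
As $b^+(X)=0$, Lemma~\ref{flat} shows that both configurations are unobstructed. In each case the gluing parameter is absorbed by the stabilizers of the pieces. The gluing theorem \cite[\S4.4]{D3} gives exactly one end of $\M$ for each. These ends are parameterized by $T$, and are asymptotic, together with their tangent vectors, to the families $A_\theta$ and $A_\alpha$.

Hence $\M$ consists of circles and one arc, which joins the two ends. Traverse the arc from the $A_\theta$ end to the $A_\alpha$ end. At the start, $I$ moves along the incoming cylinder towards $X$. At the finish, it moves along the outgoing cylinder away from $X$. In both places it moves in the positive direction, so the tangent vector gives the orientation defined by $v$. Transport along the arc therefore carries $v$ to $v$, and $\epsilon(X)=1$. \qed

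\section{Construction of the torsion class}

Here we prove Lemma~\ref{unit}. Let
\[
D=\langle x,y\mid x^5=y^2=1,\ yxy=x^{-1}\rangle
\]
be a dihedral subgroup of $\Gamma/\{\pm1\}$, and let $D^*\subset\Gamma$ be its preimage. Both $\ad\theta$ and $\ad\alpha$ factor through $\Gamma/\{\pm1\}$, so $\chi$ makes sense on invertible matrices over $\Z D$.

Put $n=(1-x)y$ and $u=1+n$ in $\Z D$. Then $n^2=2-x-x^{-1}$, so
\[
(1+n)(1-n)=x+x^{-1}-1 .
\]
The right side has inverse $x^2+x^{-2}-1$. Hence $u$ is a unit.

Clearly $\ad\theta(u)=1$. Under $\ad\alpha$, the element $x$ is a rotation through an angle $\varphi\in\{\pm2\pi/5,\pm4\pi/5\}$, and $y$ is a half-turn about a perpendicular axis. On the axis of $x$, the unit $u$ acts as the identity. On the perpendicular plane, $n=y-xy$ is a difference of two reflections. So it has trace zero there, and its square is $2-2\cos\varphi$. It follows that
\[
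\det\ad\alpha(u)=1-(2-2\cos\varphi)=2\cos\varphi-1<0 .
\]
Thus $\chi(u)=-1$.

It remains to lift to $\Z D^*$. We have $\F_2D\cong\F_2[\Z/2]\times M_2(\F_4)$, where the first factor is obtained by setting $x=1$. The image of $u$ in that factor is $1$, and $K_1(M_2(\F_4))=\F_4^\times$ has order three. So $u^3$ is trivial in $K_1(\F_2D)$. For some $k$, the reduction of $\operatorname{diag}(u^3,1,\dots,1)\in GL_k(\Z D)$ is then a product of elementary matrices. Lift these to $\Z D$ and divide by their product. We obtain $U\in GL_k(\Z D)$ with $U\equiv1\bmod2$ and $\chi(U)=-1$.

Let $z\in D^*$ be the central involution. The ideal $(1+z)\Z D^*$ maps bijectively onto $2\Z D$. Hence $U$ and $U^{-1}$ lift uniquely to matrices congruent to $1$ modulo this ideal, and by uniqueness the lifts are mutually inverse. The class $\tau\in\Wh(\Gamma)$ of the lift of $U$ has $\chi(\tau)=-1$. \qed

\section{Proof of Theorem~\ref{torsion}}

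We begin with some linear algebra. Let $H=H^+\oplus H^-$ be an orthogonal splitting of a non-degenerate real quadratic space into positive and negative parts, with $\dim H^+=m$. An isotropic subspace of dimension $m$ projects isomorphically onto $H^+$, so a basis of it orients $H^+$.

\begin{lemma}\label{linear}
Let $(\ell_i)$ and $(\ell'_j)$ be bases of two isotropic subspaces of dimension $m$, and suppose that $\det(\ell_i\cdot\ell'_j)\neq0$. The two induced orientations of $H^+$ differ by the sign of this determinant.
\end{lemma}

\begin{proof}
The subspaces are the graphs of isometric embeddings $J,J'\colon H^+\to H^-$, for the definite norms. For $p,q\in H^+$,
\[
(p+Jp)\cdot(q+J'q)=\langle p,(1-J^*J')q\rangle .
\]
Since $\|J^*J'\|\le1$, we have $\det(1-J^*J')\geq0$. The hypothesis makes this determinant positive, and the claim follows.
\end{proof}

Now let $X$ be a cobordism with $b^+(X)=0$. Let $S$ be a connected sum of $k$ two-sphere bundles over $S^2$, with oriented fibres $B_1,\dots,B_k$. On $X\#S$, trivialize $a\in\{\theta,\alpha\}$ over the summand $S$, and let $e_1,e_2,e_3$ be a fixed basis of $\mathfrak{su}(2)$. The Poincar\'e duals of the cycles $B_i\otimes e_j$ span an isotropic subspace of $H^2(X\#S;\ad a)$ of dimension $3k$. They define an element $o_a(B)\in O(X\#S;a)$. It does not depend on the trivialization, because $SU(2)$ is connected.

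\begin{lemma}\label{stable}
$t_{X\#S}\bigl(o_\theta(B)\bigr)=\epsilon(X)\,o_\alpha(B)$.
\end{lemma}

\begin{proof}
This is an excision argument. Remove a point from each of $\widehat X$ and $S$, obtaining manifolds $\widehat X^\circ$ and $S^\circ$ with a cylindrical end modelled on $S^3$. Make this end decaying on $\widehat X^\circ$ and growing on $S^\circ$.

By Lemma~\ref{flat}, both $\delta_\theta$ and $\delta_\alpha$ are invertible on $\widehat X^\circ$. So for large $T$ the operators at $A_\theta$ and $A_\alpha$ on $\widehat X^\circ$ are onto, with kernel $\R v$. Fix such a $T$. Choose a path $A_s$ from $A_\theta$ to $A_\alpha$ consisting of connections which are trivial on the new end, with a continuous choice of trivialization. Transport in $\det\delta$ along this path carries $v$ to $\epsilon^\circ v$, for some sign $\epsilon^\circ$.

On $S^\circ$ the trivial connection gives an injective operator with cokernel $H^+(S)\otimes\mathfrak{su}(2)$, again by Lemma~\ref{flat}. Choose a compactly supported $\eta$ which projects isomorphically onto this cokernel, inducing the same orientation as the $B_i\otimes e_j$. The augmented operator on $S^\circ$ is invertible.

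Glue $S^\circ$ to $\widehat X^\circ$ along a neck of large length $R$. Proposition~\ref{glue} identifies the determinant lines along the glued path, continuously in $s$, with
\[
\det\delta_{A_s}\otimes\det(\R^{3k})^* .
\]
At the two endpoints, $v$ and $\eta$ give the orientations associated in Section~\ref{sign} with $o_\theta(B)$ and $o_\alpha(B)$. To see this, note first that for large $R$ the harmonic self-dual forms on the sum are close to those on $S^\circ$. Second, Proposition~\ref{glue} applies at the endpoints for all large $T$ and $R$ simultaneously, so the order in which they are chosen is immaterial.

Hence $t_{X\#S}(o_\theta(B))=\epsilon^\circ o_\alpha(B)$. The same argument with $S^4$ in place of $S$ gives $\epsilon(X)=\epsilon^\circ$.
\end{proof}

Let $Z$ be a smooth $h$--cobordism from $X_0$ to $X_1$. Then $X_1$ is also a cobordism with $b^+=0$. By handle trading, which is valid in dimension five, $Z$ has a decomposition with $k$ two-handles, $k$ three-handles and no others. Let $V$ be the middle level. Let $B_i\subset V$ be the belt spheres of the 2--handles and $B_j'\subset V$ the attaching spheres of the 3--handles. Their intersection matrix $U\in GL_k(\Z\Gamma)$ represents the torsion of $Z$, up to conventions of sign and involution which do not affect $\chi$.

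The 2--handles are attached along null-homotopic circles, since $\pi_1(X_0)\to\pi_1(Z)$ is injective. These circles are isotopic to an unlink in a ball. Thus $V\cong X_0\#S$ relative to the boundary, with $S$ as above and with the $B_i$ as fibres. Turning $Z$ upside down gives $V\cong X_1\#S'$, with the $B_j'$ as fibres. Lemma~\ref{stable} and the naturality of $t_V$ give
\[
t_V\bigl(o_\theta(B)\bigr)=\epsilon(X_0)\,o_\alpha(B),\qquad
t_V\bigl(o_\theta(B')\bigr)=\epsilon(X_1)\,o_\alpha(B').
\]
With coefficients in $\ad a$, the matrix pairing the $B_i\otimes e_p$ with the $B_j'\otimes e_q$ is $\ad a(U)$. By Lemma~\ref{linear},
\[
o_a(B')=\sign\det\bigl(\ad a(U)\bigr)\,o_a(B),\qquad a=\theta,\alpha .
\]
Combining these equations,
\[
\epsilon(X_1)=\chi(U)\,\epsilon(X_0).
\]
By Proposition~\ref{positive} both values of $\epsilon$ equal $1$. Therefore $\chi(U)=1$. \qed

\section{Proof of Theorem~\ref{main}}\label{proof2}

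We use two theorems of Freedman and Quinn, for compact topological 4--manifolds with finite fundamental group. Every element of the Whitehead group is the torsion of a topological $h$--cobordism \cite[Theorem 11.1A]{FQ}. An $h$--cobordism with zero torsion has a product structure extending the given one on its base and sides \cite[Theorem 7.1A]{FQ}.

Since $S^1\times P$ has an orientation reversing diffeomorphism, we may assume that $N$ is negative definite. Write $S^1=\R/2\Z$, and form the connected sum inside $(1,2)\times P$. The infinite cyclic cover $\widetilde M$ is cut by the hypersurfaces $P_j=\{j\}\times P$, $j\in\Z$, into cobordisms $C_j$ from $P_j$ to $P_{j+1}$. For even $j$, $C_j$ is a product. For odd $j$, it is the connected sum of a product with $N$.

\medskip
\textbf{Step 1: The pseudo-isotopy.}\quad
Take $\tau$ as in Lemma~\ref{unit}. Let $Z_0$ be a topological $h$--cobordism on $C_0$ with torsion $\tau$, and call its other end $W$. Let $Z_1$ be one on $C_1$ with torsion $-\tau$. Translating by the deck group gives $h$--cobordisms $Z_j$ on $C_j$ for all $j$. Glue them side by side, along the walls $P_j\times[0,1]$, to form a manifold $\mathcal Z$ on which the deck group acts.

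By the sum formula, $Z_0\cup Z_1$ and $Z_{-1}\cup Z_0$ both have zero torsion. So both are products. Translating these product structures gives two equivariant homeomorphisms
\[
\Phi,\Psi\colon\mathcal Z\to\widetilde M\times[0,1]
\]
which are the identity on the base. The map $\Phi$ is the identity on the walls with $j$ even, and $\Psi$ on the walls with $j$ odd.

The composite $\Psi\Phi^{-1}$ is the identity on $\widetilde M\times\{0\}$. Let $\widetilde f$ be its restriction to $\widetilde M\times\{1\}$. Then $\widetilde f$ descends to a homeomorphism $f$ of $M$, and to a homeomorphism $f_m$ of each finite cyclic cover $M_m$. All of these are pseudo-isotopic to the identity. This proves (i) and the corresponding part of (iii).

Put $Q=\widetilde f(P_0)$. Since $\Phi$ is the identity on the wall $P_0\times[0,1]$, we have $Q=\Psi(P_0\times\{1\})$. So $\Psi$ carries $W$ onto the region between $Q$ and $P_1$. For $n>1$ put $K_n=C_1\cup\dots\cup C_{n-1}$. The region between $Q$ and $P_n$ is then homeomorphic to $W\cup K_n$. This is the top of the topological $h$--cobordism
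\[
Y_n=Z_0\cup\bigl(K_n\times[0,1]\bigr).
\]
The base of $Y_n$ is the smooth cobordism $C_0\cup K_n$, which has $b^+=0$, and the torsion of $Y_n$ is $\tau$.

\medskip
\textbf{Step 2: An isotopy would smooth the top of $Y_n$.}\quad
Suppose that, for some $m\geq1$, an ambient isotopy of $M_m$ carries the image of $Q$ to a smooth submanifold. This is the case if $f_m$ is isotopic to a diffeomorphism. Lift the isotopy to an isotopy $h_s$ of $\widetilde M$ starting at the identity. Then $Q'=h_1(Q)$ is a smooth hypersurface.

The union of the sets $h_s(Q)$ is compact, so it lies strictly to the left of $P_n$ for some $n>1$. By the isotopy extension theorem \cite{EK}, there is an ambient isotopy which agrees with $h_s$ on $Q$ and has compact support to the left of $P_n$. It carries the region between $Q$ and $P_n$ onto the region between $Q'$ and $P_n$, and the latter region is a smooth manifold.

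Thus $W\cup K_n$ has a smooth structure which is standard on $P_n$. Every homeomorphism between smooth 3--manifolds is isotopic to a diffeomorphism. After an isotopy in a collar, we may therefore assume that the structure is standard on the other boundary component too.

\medskip
\textbf{Step 3: Smoothing $Y_n$.}\quad
The base, sides and top of $Y_n$ now have compatible smooth structures. In dimension five, the only obstruction to extending them over $Y_n$ is the Kirby--Siebenmann class \cite[Essay IV]{KS}. It lies in
\[
H^4(Y_n,\partial Y_n;\Z/2)\cong H_1(Y_n;\Z/2)\cong H_1(\Gamma;\Z/2)=0 .
\]
So $Y_n$ is a smooth $h$--cobordism on $C_0\cup K_n$. Its torsion is still $\tau$, by the topological invariance of torsion \cite[Essay III]{KS}. Since $\chi(\tau)=-1$, this contradicts Theorem~\ref{torsion}.

No isotopy as in Step 2 can therefore exist, for any $m$. This proves (ii) and completes (iii). \qed

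\end{document}
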